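\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ms}{\textsc{Min}}\newcommand{\mov}{\textsc{Mov}}
\newcommand{\cat}{\mathrm{CAT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Artin groups and nonpositive curvature]{Spherical and euclidean
  Artin groups that are not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the Artin groups of types $D_4$, $F_4$ and $H_4$ do not
  act geometrically on any $\cat(0)$ space, and that the same is true of
  every Artin group with a parabolic subgroup of one of these types. Thus
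  an irreducible spherical Artin group of rank at least four can be
  $\cat(0)$ only in types $A$ and $B$, and an irreducible euclidean Artin
  group of rank at least five only in types $\widetilde A$ and
  $\widetilde C$. These are the types that come from braid groups.
\end{abstract}

\maketitle

A group is $\cat(0)$ when it acts geometrically, that is properly and
cocompactly by isometries, on a proper $\cat(0)$ space. Which Artin groups
have this property is a long-standing question \cite{Ch}, and the spherical
and euclidean ones are its classical test cases. The answer is positive for
spherical Artin groups of rank three \cite{Br00} and for braid groups on at
most seven strands \cite{BM10,HKS16,Je23}. In each case the space is built
from an interval of reflection factorizations of a spherical isometry. The
analogous intervals for euclidean isometries were described by N.~Brady and
McCammond \cite{BM15}, and they underlie the structure theory of euclidean
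Artin groups \cite{MS17}. In the other direction, a recent preprint
\cite{OA1} gives an Artin group that is not $\cat(0)$. It has $116$
generators and is neither spherical nor euclidean.

Here we show that the property already fails for spherical Artin groups
with four generators. Our main result, Theorem~\ref{thm:main}, is that
\emph{an Artin group with a parabolic subgroup of type $D_4$, $F_4$ or
$H_4$ is not $\cat(0)$}. This settles the question for every irreducible
spherical type other than $A_n$ and $B_n$, and for every irreducible
euclidean type other than $\widetilde A_n$, $\widetilde C_n$,
$\widetilde B_3$ and $\widetilde G_2$. In particular, Garside groups need
not be $\cat(0)$.

The closest earlier work is that of T.~Brady and McCammond \cite{BM10}, who
found short loops in some noncrossing partition lattices of rank four.
These loops rule out one metric on one complex. We show that loops of the
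same kind reappear at infinity in every $\cat(0)$ space on which the group
could act geometrically. Computing with translation lengths is a method
that goes back at least to \cite{KL96}, and it was used for Artin groups by
N.~Brady and Crisp \cite{BC02}. The rigidity we find in type $A_3$ is in
the spirit of Crisp and Paoluzzi's classification of low-dimensional
$\cat(0)$ structures for the four-strand braid group \cite{CP05}.

The first three sections collect tools. The next two determine the angles
between the fixed points at infinity of the centers of parabolic subgroups,
and the sixth shows that certain arcs at infinity cannot branch. The last
three produce a triangle that violates the $\cat(1)$ inequality and then
pass to larger groups.

\section{Nonpositive curvature}\label{sec:cat0}

The facts in this section can be found in Chapters II.1, II.6, II.7 and
II.9 of \cite{BH99}. Throughout, $G$ acts geometrically on a proper
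$\cat(0)$ space $X$.

\begin{defn}[Boundaries]
  The boundary $\partial X$ is always given the angular metric $\angle$,
  which makes it a $\cat(1)$ space. Thus points at distance less than $\pi$
  are joined by a unique geodesic, local geodesics of length at most $\pi$
  are geodesics, and closed local geodesics have length at least $2\pi$.
  The boundary of a closed convex subspace embeds isometrically in
  $\partial X$, and the boundary of a product is a spherical join. An
  element $g$ of infinite order has a translation length $|g|>0$ and an
  attracting point $g^+\in\partial X$.
\end{defn}

\begin{prop}[Centralizers]\label{prop:cent}
  The centralizer $C(H)$ of a finitely generated subgroup $H<G$ is a
  $\cat(0)$ group. If $H\cong\Z^k$, then its min-set splits as
  $\ms(H)=Y\times\R^k$, the group $C(H)$ preserves this splitting and acts
  on $\R^k$ by translations, and $C(H)/H$ acts geometrically on $Y$.
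\end{prop}

\begin{proof}
  For large $R$, the points moved at most $R$ by each generator of $H$ form
  a nonempty closed convex set. If $gx$ is such a point and $x$ lies in a
  fixed compact set, then there are only finitely many possibilities for
  the conjugates of the generators by $g^{-1}$. So $g$ lies in finitely
  many cosets of $C(H)$, and $C(H)$ acts cocompactly. The rest is the flat
  torus theorem \cite[II.7.1 and II.6.10]{BH99}.
\end{proof}

We call $Y$ the \emph{cross section} of $H$.

\begin{defn}[Inner products]\label{def:ip}
  For commuting $g,h\in G$, let $\ip gh=\frac12(|gh|^2-|g|^2-|h|^2)$. This
  is the inner product of their translation vectors in a common invariant
  flat, so $\ip gh=|g|\,|h|\cos\angle(g^+,h^+)$. It is invariant under
  conjugation, and $h\mapsto\ip gh$ is a homomorphism on $C(g)$. If
  $g,h\in C(H)$ commute and $v\colon C(H)\to\R^k$ is the translation part,
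  then
  \begin{equation}\label{eq:split}
    \ip gh=\ip gh_0+v(g)\cdot v(h),
  \end{equation}
  where the subscript $0$ refers to the action on the cross section. When
  $g$ and $h$ generate $\Z^2$, the geodesic from $g^+$ to $h^+$ lies in the
  boundary of their flat. We call it the \emph{edge} $[g,h]$.
\end{defn}

\section{Artin groups}\label{sec:artin}

All Artin groups in this article have finitely many standard generators
$\sigma_i$. For the basic theory in spherical type see \cite{BS72,De72}.

\begin{defn}[Parabolic subgroups]
  A \emph{parabolic subgroup} $L$ of an Artin group $A$ is a conjugate of a
  subgroup generated by standard generators. Its \emph{reflections} are the
  reflections in its image in the Coxeter group $W$. When $L$ is spherical,
  the square of its Garside element is a central element $z_L$ of $L$. We
  write $z_{ij}=(\sigma_i\sigma_j)^{m_{ij}}$ when $L$ is generated by
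  $\sigma_i$ and $\sigma_j$. When $A$ is irreducible and spherical of
  rank~$n$, its center $Z(A)$ is infinite cyclic, and $\bar A=A/Z(A)$ has
  virtual cohomological dimension $n-1$. Exponent sums show that two
  elements commute in $\bar A$ iff their lifts commute in $A$.
\end{defn}

We use two known facts. A parabolic subgroup of $A$ that is contained in a
parabolic subgroup $P$ is parabolic in $P$ \cite{BP23}. And if $A$ is
irreducible and spherical and $P$ is an irreducible parabolic subgroup of
corank one, then $P\times Z(A)$ has finite index in the centralizer of
$Z(P)$ \cite{Pa97}. Thus, when $\bar A$ acts geometrically, $\bar P$ acts
geometrically on the cross section of $Z(P)$.

\begin{rem}[Winding numbers]\label{rem:wind}
  The abelianization of the pure subgroup $\ker(A\to W)$ is free abelian on
  the reflections, and the image of $z_L$ is the indicator function of the
  reflections of $L$. Suppose that the indicator functions of
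  $L_1,\ldots,L_k$ and the constant function are linearly independent. Then
  $z_{L_1}^{n_1}\cdots z_{L_k}^{n_k}$ is trivial in $\bar A$ only when every
  $n_i$ is zero.
\end{rem}

The next lemma is a version of the lantern relation.

\begin{lem}[Lanterns]\label{lem:lantern}
  Let $P$ be a spherical Artin group mapping to $G$ and let $\sigma$ be a
  standard generator. Then
  \[ \ip\sigma{z_P}-2|\sigma|^2=
     \sum_i\bigl(\ip{\tau_i}{z_{L_i}}-2|\sigma|^2\bigr), \]
  with one term for each rank two parabolic subgroup of the Coxeter group
  containing the reflection of $\sigma$. Here $L_i$ is a standard parabolic
  subgroup with a standard generator $\tau_i$, and the image of this pair
  in the Coxeter group is conjugate to that subgroup and that reflection.
\end{lem}

\begin{proof}
  By Deodhar's decomposition \cite{De82}, the Garside element factors as
  $\Delta=\sigma\nu_1\cdots\nu_k$, where $\nu_i=\tau_i^{-1}\Delta_{L_i}$,
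  $\tau_1=\sigma$ and $\tau_i\nu_i=\nu_i\tau_{i+1}$. Let
  $g_i=\nu_1\cdots\nu_{i-1}$, so that $g_i\tau_ig_i^{-1}=\sigma$. Every
  reflection is an inversion of the longest element exactly once, so the
  images of the groups $g_iL_ig_i^{-1}$ list the subgroups in question
  without repetition. Reversing words fixes Garside elements, and therefore
  \[ z_P\sigma^{-2}=\nu_1\cdots\nu_k\,\nu_k^{\rm rev}\cdots\nu_1^{\rm rev}
     =\prod_{i=k}^{1} g_i\,(z_{L_i}\tau_i^{-2})\,g_i^{-1}. \]
  Each factor on the right commutes with $\sigma$. Now apply the
  homomorphism $\ip\sigma\cdot$.
\end{proof}

When $L_i$ has commuting generators $\tau_i$ and $\tau_i'$, its term is
$2\ip{\tau_i}{\tau_i'}$. The numbers of terms of each type are as follows.
The two columns for $B_3$ are for the classes with six and three
reflections.
\[
\begin{array}{c|ccccccc}
 & A_3 & B_3 & B_3 & H_3 & D_4 & F_4 & H_4\\ \hline
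A_1\times A_1 & 1&1&2&2&3&6&15\\
A_2 & 2&2&0&2&4&4&10\\
B_2\text{ or }I_2(5) &0&1&2&2&0&3&6
\end{array}
\]

\section{Paths at infinity}

\begin{lem}[Tree-like cross sections]\label{lem:tree}
  Let $A$ be irreducible and spherical of rank $n$, let $\bar A$ act
  geometrically, and let $Y$ be the cross section of a subgroup
  $H\cong\Z^{n-2}$. Distinct points of $\partial Y$ are at distance $\pi$.
  Two elements of infinite order in $C(H)/H$ with no common nontrivial
  power have no common endpoint in $\partial Y$.
\end{lem}

\begin{proof}
  By \cite[II.6.12]{BH99}, $C(H)$ has a torsion-free subgroup of finite
  index of the form $\Z^{n-2}\times K$. Its cohomological dimension is at
  most $n-1$, so $K$ is free by Stallings' theorem. Thus $C(H)/H$ and $Y$
  are hyperbolic, and both assertions follow.
\end{proof}

\begin{defn}[Reduced paths]
  Suppose that $A$ has rank three. A linear or cyclic sequence $(g_i)$ in
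  $\bar A$ is \emph{reduced} if consecutive terms generate $\Z^2$ and no
  nontrivial power of $g_{i+1}$ lies in the group generated by $g_{i-1}$
  and $g_i$. It remains reduced when some of its terms are inverted.
\end{defn}

\begin{lem}[Local geodesics]\label{lem:local}
  The edges $[g_i,g_{i+1}]$ of a reduced sequence form a local geodesic.
  In particular, the lengths of the edges of a reduced cycle add up to at
  least $2\pi$.
\end{lem}

\begin{proof}
  By Lemma~\ref{lem:tree}, $\partial\ms(g_i)$ is a union of arcs of length
  $\pi$, its \emph{longitudes}, that meet only at the two poles, and the
  two edges at $g_i^+$ run along different longitudes. Two longitudes form
  an isometrically embedded circle.
\end{proof}

\section{Angles in rank three}\label{sec:three}

In this section $P$ has generators $\sigma_1,\sigma_2,\sigma_3$ with
$m_{12}=3$, $m_{13}=2$ and $m_{23}=m\in\{3,4,5\}$, so its type is $A_3$,
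$B_3$ or $H_3$. We fix a geometric action of $\bar P$.

\begin{defn}[Standard actions]\label{def:std}
  The \emph{constants} of the action are
  \begin{gather*}
    a=|\sigma_2|^2,\qquad b=|\sigma_3|^2,\qquad c=\ip{\sigma_1}{\sigma_3},\\
    y=\ip{\sigma_2}{z_{12}},\qquad p=\ip{\sigma_2}{z_{23}},\qquad
    q=\ip{\sigma_3}{z_{23}}.
  \end{gather*}
  Note that $|z_{12}|^2=6y$ and $|z_{23}|^2=m(p+q)$. When $m$ is odd, $a=b$
  and $p=q$, and when $m=3$, $p=y$. The action is \emph{standard} if there
  is a homomorphism $\lambda\colon P\to\R$ with
  \[ |\sigma_i|^2=2\lambda(\sigma_i)^2,\quad
     c=-\lambda(\sigma_1)\lambda(\sigma_3),\quad
     \ip{\sigma_i}{z_{ij}}=\tfrac12\lambda(\sigma_i)\lambda(z_{ij})
     \ \text{ for } |i-j|=1. \]
\end{defn}

By Remark~\ref{rem:wind}, the \emph{pentagon}
$(\sigma_1,z_{12},\sigma_2,z_{23},\sigma_3)$ is a reduced cycle. Let
$\theta$, $\theta'$ and $\theta''$ be the lengths of the edges
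$[\sigma_1,\sigma_3]$, $[\sigma_2,z_{12}]$ and $[\sigma_2,z_{23}]$.

\begin{prop}[Type $A_3$]\label{prop:A3}
  If $m=3$, then the action is standard.
\end{prop}

\begin{proof}
  Lemma~\ref{lem:lantern} gives $y=a-c$, so
  $\cos\theta'=\sqrt{y/6a}=\sin(\theta/2)/\sqrt3$. The pentagon gives
  $\theta+4\theta'\ge2\pi$. Thus $\cos\theta'\le\sin(\theta/4)$, which means
  $\theta\ge2\pi/3$. After inverting $\sigma_1$, it gives
  $\theta'\ge\theta/2$, which means $\theta\le2\pi/3$. So $c=-a/2$ and
  $y=3a/2$.
\end{proof}

\begin{prop}[Type $H_3$]\label{prop:H3}
  If $m=5$ and $y=3(a+c)$, then the action is standard.
\end{prop}

\begin{proof}
  The hypothesis says that $\theta'=\theta/2$. Lemma~\ref{lem:lantern}
  gives $y+p+2c=3a$, so $p=-5c$ and $2\cos^2\theta''=-\cos\theta$, where
  $\cos\theta''>0$. The pentagon gives $\theta''\ge\pi-\theta$. Thus
  $\cos\theta''\le2\cos^2\theta''$, and $\cos\theta\le-\frac12$. After
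  inverting $\sigma_1$, it gives $\theta''\ge\theta/2$, and
  $\cos\theta\ge-\frac12$. So $c=-a/2$, $y=3a/2$ and $p=5a/2$.
\end{proof}

\begin{prop}[Type $B_3$]\label{prop:B3}
  If $m=4$, then one of the following holds.
  \begin{enumerate}
  \item The action is standard, and in particular $3a=2y$.
  \item $y=-3c$ and $b=-2c$.
  \item $3a>2y$, $p<0$ and $q=-2p$.
  \end{enumerate}
\end{prop}

\begin{proof}
  The group $\bar P$ consists of the mapping classes of a sphere with
  punctures $0,1,2,3,\infty$ that fix $0$ and $\infty$ \cite{CC05}. The
  elements $t=\sigma_2^2$, $s=\sigma_3$, $u=(\sigma_2\sigma_3)^2$ and
  $r=z_{12}$ are Dehn twists about curves enclosing the pairs $\{1,2\}$,
  $\{0,1\}$, $\{3,\infty\}$ and $\{0,\infty\}$. Every Dehn twist is
  conjugate to one of these, and pairs of disjoint curves are classified by
  their types. Let the edges of types $ts$, $tu$, $su$ and $tr$ have
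  lengths $\pi/2$ minus $\delta_1$, $\delta_2$, $d$ and $e$, respectively.
  Set $\gamma_i=\sin\delta_i$ and $k=2\sin d$.

  By the lantern relation, each twist is a product of three twists about
  curves disjoint from its own. Taking inner products gives
  $|r|=3|t|\sin e$, so that $e>0$, and then
  \begin{equation}\label{eq:kernel}
    \begin{pmatrix}1-3\sin^2e&-\gamma_1&-\gamma_2\\
      -\gamma_1&1&-k\\-\gamma_2&-k&1\end{pmatrix}
    \begin{pmatrix}x_t\\x_s\\x_u\end{pmatrix}=0
  \end{equation}
  for $(x_t,x_s,x_u)=(|t|,|s|,|u|)$. With
  $C_\pm=\cos(\delta_1\pm\delta_2)$, the vanishing of the determinant reads
  \begin{equation}\label{eq:det}
    (C_+-k)(C_-+k)=3(1-k^2)\sin^2e .
  \end{equation}

  Place the five punctures on a circle. The curves around adjacent pairs
  give a reduced pentagon. The cyclic orders $(0,1,2,3,\infty)$ and
  $(0,1,\infty,2,3)$, with suitable terms inverted, give
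  \begin{equation}\label{eq:ineq}
    |\delta_1\pm\delta_2|\le\tfrac\pi2-2e\mp d,\qquad
    |\delta_1\pm\delta_2|\le\tfrac\pi2\mp3d .
  \end{equation}
  In particular $|d|\le\pi/6$. Next place $1,2,3$ on a circle separating
  $0$ from $\infty$. The curves around its three arcs and around the three
  unions of two arcs give a reduced hexagon, so $e\le\pi/6$. We may negate
  $(\delta_2,d,x_u)$ or $(\delta_1,d,x_s)$ without affecting
  \eqref{eq:kernel}--\eqref{eq:ineq} or the formulas
  $\ip ts=\gamma_1x_tx_s$ and $\ip tu=\gamma_2x_tx_u$. So assume $d\ge0$,
  and remember only that $x_t$, $x_s$ and $x_u$ are nonzero. Then
  \[ C_+\ge\sin(2e+d),\qquad C_+\ge\sin3d,\qquad C_-\ge\sin(2e-d). \]
  When $k=1$ we have $C_+=1$, and \eqref{eq:kernel} gives
  $\gamma_2=-\gamma_1$ and $\gamma_1^2=1-3\sin^2e$.

  Suppose that $d>e$. Then $C_+-k\ge(1-k^2)\sin d$. Since
  $\sin d\cos(d-e)\ge\sin e$, we also have
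  \[ (C_-+k)\sin d\ge2\sin e\cos(d-e)\sin d+\sin^2d>3\sin^2e. \]
  So \eqref{eq:det} forces $k=1$. But then $C_-=6\sin^2e-1$, and this is
  less than $\sin(2e-\pi/6)=\sqrt3\sin e\cos e+\sin^2e-\frac12$ because
  $e<\pi/6$. This contradiction shows that $d\le e$.

  Now both factors on the left of the identity
  \begin{multline*}
    (\sin(2e+d)-k)(\sin(2e-d)+k)\\
    =3(1-k^2)\sin^2e+(\sin^2e-\sin^2d)(1-4\sin^2e)
  \end{multline*}
  are nonnegative, as is its last term. By \eqref{eq:det}, $d=e$ or
  $e=\pi/6$, and $C_\pm=\sin(2e\pm d)$. (When $k=1$, use the value of
  $\gamma_1^2$ found above.) After a change of signs,
  $\{\delta_1,\delta_2\}=\{-d,\pi/2-2e\}$. If $d<e=\pi/6$, the last two rows
  of \eqref{eq:kernel} force $x_s=0$ or $x_u=0$. So $d=e$.

  If $e=\pi/6$, then $4c^2=ab$ and $3a=2y$. Lemma~\ref{lem:lantern} gives
  $p=4a-2c-2y$ and $q=b-2c$, and the action is standard. If $e<\pi/6$, then
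  $3a>2y$. When $\delta_1=-d$, solving \eqref{eq:kernel} gives
  $x_s=x_t\sin e$, so $\ip ts=-|s|^2$ and $\ip tr=3|s|^2$. This is~(2).
  When $\delta_2=-d$, we find in the same way that $p=\ip tu=-|u|^2$. Since
  $|u|^2=p+q$, this is~(3).
\end{proof}

\section{Angles in rank four}\label{sec:four}

In this section $A$ has type $D_4$, $F_4$ or $H_4$, and we assume that
$\bar A$ acts geometrically on $X$. In type $D_4$ the central vertex of the
diagram is numbered~$2$. The other two diagrams are paths numbered in
order, with $m_{23}=4$ in type $F_4$ and $m_{34}=5$ in type $H_4$. In type
$F_4$, let $P$ and $P'$ be generated by $\sigma_1,\sigma_2,\sigma_3$ and by
$\sigma_2,\sigma_3,\sigma_4$.

\begin{prop}[Rigidity]\label{prop:rigid}
  One of the following holds.
  \begin{enumerate}
  \item For each proper irreducible parabolic subgroup $L$, one can choose
    an endpoint $\xi_L$ of the axis of $z_L$ so that
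    $\cos\angle(\xi_L,\xi_{L'})$ is $1/\sqrt3$ when $L\subset L'$ have
    consecutive ranks, $1/3$ when $L\subset L'$ have ranks $1$ and $3$, and
    $-1/3$ when $L$ and $L'$ are the factors of a parabolic subgroup of
    type $A_1\times A_1$.
  \item The type is $F_4$ and, after rescaling $X$, we have
    $\ip{\sigma_1}{\sigma_3}=-1$ and
    \begin{gather*}
      \ip{\sigma_2}{z_{12}}=\ip{\sigma_2}{z_P}=
      \ip{\sigma_3}{z_{34}}=\ip{\sigma_3}{z_{P'}}=6,\\
      \ip{\sigma_2}{z_{P'}}=6|\sigma_2|^2-12,\qquad
      \ip{\sigma_3}{z_{P}}=6|\sigma_3|^2-12.
    \end{gather*}
  \end{enumerate}
\end{prop}

\begin{proof}
  For each irreducible standard parabolic subgroup $Q$ of rank three, the
  results of Section~\ref{sec:three} apply to the cross section of $Z(Q)$,
  and \eqref{eq:split} holds on $Q$ with $v(g)=\ip g{z_Q}/|z_Q|$.

  Suppose that all of these actions are standard, and that there is a
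  homomorphism $\lambda$ on $A$ whose restriction to each $Q$ is as in
  Definition~\ref{def:std} and equals $\pm2v$. For $L\subset L'$, the inner
  product $\ip{z_L}{z_{L'}}$ is then $\lambda(z_L)\lambda(z_{L'})$ times
  $9/4$, $3/4$ or $1/4$, according as $L'$ has rank $1$, $2$ or $3$. For
  the factors of $A_1\times A_1$ the multiplier is $-3/4$. So (1) holds,
  with $\xi_L$ the attracting point of whichever of $z_L^{\pm1}$ has
  $\lambda>0$.

  In types $D_4$ and $H_4$ all generators are conjugate. Let $\lambda$ and
  $v$ denote the values on a generator for a subgroup of type $A_3$
  (Proposition~\ref{prop:A3}). The equations
  $|\sigma_2|^2=2\lambda^2+v^2$ and $\ip{\sigma_2}{z_{12}}=3\lambda^2+6v^2$
  determine $\lambda^2$ and $v^2$, so these squares are the same for every
  $Q$ whose action is standard. Note that $y=3(a+c)$ holds for a standard
  action of type $A_3$ and is unaffected by the last term of
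  \eqref{eq:split}. In type $H_4$ all commuting pairs of generators are
  conjugate, so the equation also holds for the subgroup of type $H_3$,
  and Proposition~\ref{prop:H3} applies. Lemma~\ref{lem:lantern} for $A$
  now says that $-4\lambda^2-2v^2$ equals
  \begin{align*}
    &6(v^2-\lambda^2)+4(4v^2-\lambda^2)&&\text{in type }D_4,\\
    &30(v^2-\lambda^2)+10(4v^2-\lambda^2)+6(8v^2+\lambda^2)
      &&\text{in type }H_4.
  \end{align*}
  In both cases $\lambda^2=4v^2$, as required.

  In type $F_4$, let $a,b,c,y,p,q$ be defined by the formulas in
  Definition~\ref{def:std}, computed in $X$. All commuting pairs of
  generators are again conjugate. Let $(\alpha,\beta)$ and
  $(\alpha',\beta')$ be the values of $(v(\sigma_2),v(\sigma_3))$ for $P$
  and $P'$. Then $|z_P|=6(2\alpha+\beta)$ and $|z_{P'}|=6(\alpha'+2\beta')$.
  Lemma~\ref{lem:lantern} for $\sigma_2$ in $P$, $P'$ and $A$ gives
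  \begin{align*}
    6\alpha(2\alpha+\beta)&=2y+p+2c-4a,\\
    6\alpha'(\alpha'+2\beta')&=2p+4c-2a,\\
    0&=4y+3p+12c-12a .
  \end{align*}
  The symmetry of the diagram replaces $(\alpha,\beta,\alpha',\beta')$ by
  $(\beta',\alpha',\beta,\alpha)$ and gives three more equations. Solving
  them, the constants of the cross section for $P$ are
  \begin{align*}
    a_0&=2c+7\alpha^2+4\alpha\beta+\alpha'^2+2\alpha'\beta',&
    c_0&=c-\alpha\beta,\\
    b_0&=2c+2\alpha\beta+4\beta'(\alpha'+2\beta'),&
    y_0&=3c+12\alpha^2+9\alpha\beta,\\
    p_0&=4(\alpha^2+\alpha'^2+2\alpha'\beta'),&
    q_0&=4(\alpha\beta+\alpha'\beta'+2\beta'^2).
  \end{align*}
  The quantity $a_0-\frac23y_0$ and its analog for $P'$ are
  \[ \nu=\alpha'^2+2\alpha'\beta'-\alpha^2-2\alpha\beta,\qquad
     \nu'=\beta^2+2\alpha\beta-\beta'^2-2\alpha'\beta'. \]
  Up to symmetry, Proposition~\ref{prop:B3} leaves four cases.

  Case 1: $P$ satisfies its second alternative. Then
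  $c=-\alpha(2\alpha+\beta)=-\beta'(\alpha'+2\beta')$ and $y=-6c$. Since
  $y>0$ we can rescale so that $c=-1$, and the formulas above give~(2).

  Case 2: both actions are standard. With $\zeta=e^{i\pi/3}$, the equations
  $\nu=\nu'=0$ say that $(\alpha+\zeta\beta)^2=(\alpha'+\zeta\beta')^2$, so
  $(\alpha',\beta')=\pm(\alpha,\beta)$. Let $\lambda_i=\lambda(\sigma_i)$ in
  $P$. The formulas for $a_0$, $b_0$ and $c_0$ give
  $(\lambda_2+\lambda_3)^2=4(\alpha+\beta)^2$ and
  $\lambda_2^2-\lambda_3^2=4(\alpha^2-\beta^2)$. Also
  $\lambda_2+\lambda_3\ne0$, because $z_{23}$ has infinite order in
  $\bar P$. Thus $(\lambda_2,\lambda_3)=\pm2(\alpha,\beta)$. The same is
  true in $P'$, and (1) holds.

  Case 3: both satisfy the third alternative. Then $p_0$ and its analog for
  $P'$ are negative. This is impossible, since their sum is
  $4(\alpha+\beta)^2+4(\alpha'+\beta')^2$.

  Case 4: $P$ satisfies the third alternative and $P'$ the first. Let
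  $S=\alpha+\beta$ and $\ell=2\alpha+\beta>0$, define $S'$ and $\ell'$ by
  the same formulas with primes, and let $\eta=S\ell$. The equations
  $q_0=-2p_0$ and $\nu'=0$ give $S'\ell'=-\eta$ and $\ell^2-\ell'^2=4\eta$.
  It follows that
  \[ \nu=3(S^2-S'^2)-4\eta,\qquad p_0/4=S^2-3S'^2-2\eta. \]
  If $\eta\ge0$, then $\ell^2\ge\ell'^2$, so $S^2\le S'^2$ and $\nu\le0$. If
  $\eta<0$, then $4|\eta|\le\ell'^2$, so $S'^2\le|\eta|/4$ and $p_0>0$. Both
  contradict the third alternative.
\end{proof}

\section{Open edges}

So far we have used only that the boundary has no short closed local
geodesics. We also need to know that some of its arcs do not branch. In
this section $P$ has type $A_3$, $B_3$ or $H_3$, the group $\bar P$ acts
geometrically on $Y$, and $\sigma$ and $\sigma'$ are the generators of a
parabolic subgroup of type $A_1\times A_1$.

\begin{lem}[Surfaces]\label{lem:surface}
  There is a homomorphism from $\bar P$ to the mapping class group of a
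  punctured surface, and an essential simple closed curve $\gamma$, with
  the following properties. The elements $\sigma^2$ and $\sigma'^2$ are
  sent to multitwists along a common multicurve, the first involving
  $\gamma$ and the second not. The stabilizer of $\gamma$ in $\bar P$
  centralizes $\sigma$.
\end{lem}

\begin{proof}
  In types $A_3$ and $B_3$, the group $\bar P$ is a subgroup of the mapping
  class group of the five-punctured sphere, and the generators are twists
  or half twists.

  In type $H_3$ we may assume that $\sigma$ and $\sigma'$ are standard
  generators. The folding homomorphism from $P$ to the Artin group of type
  $D_6$ sends each generator to a product of two commuting generators. It
  preserves the Garside element and greedy normal forms \cite{Cr99,Go02}.
  The Artin group of type $D_6$ embeds in the mapping class group of a
  surface with boundary, with generators sent to Dehn twists \cite{PV96}
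  and the Garside element to a product of boundary twists \cite{LP01}.
  Collapse the boundary components to punctures, and let $\gamma$ be the
  curve of one of the two factors $\tau$ of $\sigma$.

  If $h\in P$ fixes $\gamma$, then its image commutes with $\tau$. After
  multiplying by a central element, $h$ is positive. If a positive element
  conjugates a generator to a generator, then so does the first factor of
  its normal form. So the successive factors of $h$ conjugate $\tau$
  through a sequence of generators of type $D_6$ and back to $\tau$. There
  is a linear map from the reflection representation of type $D_6$ to that
  of type $H_3$, equivariant for the smaller Coxeter group, which sends
  each simple root to a multiple of the corresponding simple root. Thus the
  same factors conjugate $\sigma$ through the corresponding sequence of
  generators of $P$. This holds in the Coxeter group, and hence in $P$
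  because the factors are lifts of reduced words. So $h$ commutes with
  $\sigma$.
\end{proof}

\begin{prop}[Open edges]\label{prop:open}
  For any choice of signs, the interior of the edge
  $[\sigma^{\pm1},\sigma'^{\pm1}]$ is an open subset of $\partial Y$.
\end{prop}

\begin{proof}
  Fix a marking $\mathfrak m$ of the surface and a point $y_0\in Y$. For a
  curve $\gamma'$, let $d_{\gamma'}(g,h)$ be the diameter of the projection
  of $g\mathfrak m\cup h\mathfrak m$ to the annular complex of $\gamma'$.
  These functions are equivariant and satisfy the triangle inequality. We
  use two facts from Masur and Minsky \cite[\S2.4 and Theorem~6.12]{MM00}.
  First, $d_\gamma(1,\sigma^{2i}\sigma'^{2j})$ is at least $|i|$ minus a
  constant. Second, there is a constant $M$ such that, for each $g$, only
  finitely many $\gamma'$ have $d_{\gamma'}(1,g)>M$. Applying the second
  fact to the generators gives $d_\gamma(g,h)\le Kd(gy_0,hy_0)+K$ for some
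  $K$.

  Given $\xi\in\partial Y$, choose $h_n\in\bar P$ so that $h_ny_0$ stays a
  bounded distance from the point at time $n$ on a ray to $\xi$, and let
  \[ f(\xi)=\limsup_{n\to\infty}d_\gamma(1,h_n)/n. \]
  By the last estimate, $f$ is well defined and $K$-Lipschitz for the
  angular metric. By the first fact it is positive on the interior of the
  edge.

  We claim that $f(\xi)=0$ when $\xi\notin\partial\ms(\sigma)$. In this case
  the distance from $h_ny_0$ to $\ms(\sigma)$ tends to infinity, by
  convexity. The stabilizer of $\gamma$ preserves $\ms(\sigma)$, so the
  curves $h_n^{-1}\gamma$ eventually leave every finite set. Fix $N$. The
  elements $g_j=h_{jN}^{-1}h_{(j+1)N}$ range over a finite set, and therefore
  \[ d_\gamma(h_{jN},h_{(j+1)N})=d_{h_{jN}^{-1}\gamma}(1,g_j)\le M \]
  for all large $j$. Thus $f(\xi)\le M/N$ for every $N$, proving the claim.

  It follows that an interior point of the edge has a neighborhood
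  contained in $\partial\ms(\sigma)$. By Lemma~\ref{lem:tree}, this is a
  union of longitudes, and near that point it coincides with the edge.
\end{proof}

\begin{lem}[Disjoint edges]\label{lem:disjoint}
  If two parabolic subgroups of type $A_1\times A_1$ have no reflection in
  common, then their edges are disjoint.
\end{lem}

\begin{proof}
  If the boundaries of their flats meet, there are sequences of distinct
  elements $g_n$ and $h_n$ in the two subgroups with $d(g_ny_0,h_ny_0)$
  bounded. By properness $g_n^{-1}h_n$ is constant on a subsequence, so the
  subgroups intersect nontrivially in $\bar P$. This contradicts
  Remark~\ref{rem:wind}.
\end{proof}

\section{Intervals and hexagons}

We return to the types $D_4$, $F_4$ and $H_4$. This section is
combinatorial and involves no action.

\begin{defn}[Intervals]\label{def:interval}
  Partition the vertices of the diagram into two independent sets
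  $I_0\ni1$ and $I_1$. Let $w_k$ be the product of the simple reflections
  in $I_k$, and let $w=w_0w_1$. The interval $[1,w]$ for reflection length
  is a lattice, and the reflections below an element $u$ are those whose
  roots lie in its move-set $\mov(u)$ \cite{Be03,BW02}. In the dual
  presentation of $A$ \cite{Be03}, every reflection has a preferred lift,
  and conjugation by the lift of $w$ permutes these lifts. The lifts of the
  reflections below $u$ generate a subgroup $A_u$. This is a parabolic
  subgroup with exactly those reflections. Indeed, each coatom is conjugate
  by a power of $w$ to a Coxeter element of a standard parabolic subgroup,
  and one continues by induction.
\end{defn}

\begin{defn}[Coordinates]
  Define roots $\rho_{i,j}$, for $i\in I_k$ and $j\equiv k \pmod 2$, as
  follows. Let $\rho_{i,0}$ be the simple root for $i\in I_0$, let
  $\rho_{i,-1}$ be the negative of the simple root for $i\in I_1$, and
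  require
  \begin{equation}\label{eq:knit}
    \rho_{i,j-1}+\rho_{i,j+1}=\sum_{l\ne i}2\cos(\pi/m_{il})\,\rho_{l,j}.
  \end{equation}
  Then $w\rho_{i,j}=\rho_{i,j+2}$, and the pairs $(i,j)$, with $j$ taken
  modulo the Coxeter number $6$, $12$ or $30$, index the reflections
  $r_{i,j}$ \cite{St59}. The move-set of the coatom $r_{i,j}w$ is spanned by
  the three other roots with second index $j-1$ or $j$. This is immediate
  for $j=0,1$ and follows in general by conjugation. Let $Z(i,j)$ be the
  set of indices of the reflections below this coatom.
\end{defn}

The set $Z(1,0)$ records where the coefficient of the first simple root
vanishes. These coefficients are computed from \eqref{eq:knit} in
Table~\ref{tab:knit}. The other sets that we need are obtained by shifting
$j$ and applying symmetries of the diagram.

\begin{table}[ht]
\[
\begin{array}{c|c|l|l}
 & i & j & \text{coefficients}\\ \hline
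D_4&1&0,2,4&1,0,1\\
&2&1,3,5&1,1,0\\
&3,4&0,2,4&0,1,0\\ \hline
F_4&1&0,2,\ldots&1,0,1,1,0,1\\
&2&1,3,\ldots&1,1,2,1,1,0\\
&3&0,2,\ldots&0,\sqrt2,\sqrt2,\sqrt2,\sqrt2,0\\
&4&1,3,\ldots&0,\sqrt2,0,\sqrt2,0,0\\ \hline
H_4&1&0,2,\ldots&1,0,0,\phi,0,1,\phi,0,\phi,1,0,\phi,0,0,1\\
&2&1,3,\ldots&1,0,\phi,\phi,1,\phi^2,\phi,\phi,\phi^2,1,\phi,\phi,0,1,0\\
&3&0,2,\ldots&0,1,\phi,\phi,\phi^2,\phi^2,\phi^2,2\phi,\phi^2,\phi^2,
  \phi^2,\phi,\phi,1,0\\
&4&1,3,\ldots&0,\phi,1,\phi,\phi^2,\phi,\phi^2,\phi^2,\phi,\phi^2,\phi,1,
  \phi,0,0
\end{array}
\]
\caption{The coefficient of the first simple root in $\rho_{i,j}$, where
  $\phi=2\cos(\pi/5)$.\label{tab:knit}}
\end{table}

\begin{prop}[Hexagons]\label{prop:hex}
  There are irreducible parabolic subgroups $Q$, $P_+$ and $P_-$ of rank
  three, parabolic subgroups $L_+$, $L_-$, $L_0$ and $M$ of rank two, and
  conjugates $s_\pm$ and $t_\pm$ of standard generators, with the following
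  properties.
  \begin{itemize}
  \item $L_\pm\subset Q\cap P_\pm$ has type $A_1\times A_1$ and generators
    $s_\pm$ and $t_\pm$. These give the only common reflections of $Q$ and
    $P_\pm$, and the four reflections are distinct.
  \item $L_0\subset P_+\cap P_-$.
  \item $M\subset Q$ has type $A_2$ and contains $s_+$ and $s_-$.
  \end{itemize}
  In type $F_4$, the groups $Q$ and $P_\pm$ are conjugate to $P'$ and $P$,
  and the elements $t_\pm$, $s_\pm$, $z_{L_0}$ and $z_M$ are conjugate to
  $\sigma_2$, $\sigma_3$, $z_{12}$ and $z_{34}$, respectively.
\end{prop}

\begin{proof}
  Let $Q$ be the subgroup $A_u$ for the coatom with index $(1,0)$, and let
  $P_+$, $P_-$ and an auxiliary group $N$ correspond to the coatoms listed
  below. Let $L_\pm$, $L_0$ and $M$ correspond to the meets of the coatoms
  for $Q$ and $P_\pm$, for $P_+$ and $P_-$, and for $Q$ and $N$.
  Intersecting the sets $Z(i,j)$ gives their reflections.
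  \[
  \begin{array}{c|c|c|c}
    &D_4&F_4&H_4\\ \hline
    P_+&(1,2)&(4,5)&(1,14)\\
    P_-&(1,4)&(4,7)&(1,16)\\
    N&(4,0)&(1,8)&(1,20)\\ \hline
    s_+,\,t_+&(3,0),(4,0)&(4,1),(1,2)&(1,4),(1,8)\\
    s_-,\,t_-&(3,4),(4,4)&(4,9),(1,8)&(1,24),(1,20)\\
    M&s_+,s_-,(2,5)&s_+,s_-,(4,5)&s_+,s_-,(1,14)\\
    L_0&(3,2),(4,2)&(1,4),(1,6),(2,5)&(1,10),(1,18),(3,14),\\
    &&&(4,13),(4,15)
  \end{array}
  \]
  Each meet lies above at least two reflections, so it has rank two, and
  its type is determined by the number of reflections.
\end{proof}

\section{The triangle at infinity}

The hexagon $Q,L_+,P_+,L_0,P_-,L_-$ gives a triangle in the boundary, which
we compare with a triangle on the round sphere.

\begin{defn}[Model vectors]\label{def:model}
  For $\kappa,\mu>0$, assign vectors in $\R^3$ as follows:
  \begin{align*}
    t_\pm&\mapsto(\kappa,0,1),& P_\pm&\mapsto(0,\pm\mu,1),&
    L_0&\mapsto(0,0,1),\\
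    Q&\mapsto(\kappa,0,-1),& s_\pm&\mapsto(0,\pm\mu,-1),&
    M&\mapsto(0,0,-1).
  \end{align*}
\end{defn}

\begin{lem}[Model angles]\label{lem:model}
  Suppose that $\bar A$ acts geometrically on $X$. There are $\kappa,\mu>0$
  and points $\xi_x\in\partial X$, for each symbol $x$ in
  Definition~\ref{def:model}, such that within each of the sets
  \[ \{t_\pm,s_\pm,P_\pm\},\quad\{t_\pm,s_\pm,Q\},\quad
     \{s_\pm,M,Q\},\quad\{L_0,P_\pm\} \]
  the distances equal the angles between the model vectors. For
  $x\ne L_0$, the point $\xi_x$ is an endpoint of the axis of $x$ or of
  $z_x$, as appropriate.
\end{lem}

\begin{proof}
  In the first case of Proposition~\ref{prop:rigid}, take
  $\kappa=\mu=\sqrt2$ and the points provided there. In type $D_4$, where
  $L_0$ is reducible, let $\xi_{L_0}$ be the midpoint of the points chosen
  for its factors. In the second case, take the attracting points, with
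  $\kappa^2=|\sigma_2|^2-1$ and $\mu^2=|\sigma_3|^2-1$. These numbers are
  positive by the strict Cauchy--Schwarz inequality, since
  $|z_{12}|=|z_{34}|=6$. After dividing the translation vector of each
  $z_x$ by $6$, the lengths and inner products are those of the model.
\end{proof}

\begin{thm}[Rank four]\label{thm:four}
  If $A$ has type $D_4$, $F_4$ or $H_4$, then neither $\bar A$ nor $A$ is a
  $\cat(0)$ group.
\end{thm}

\begin{proof}
  By Proposition~\ref{prop:cent} it is enough to consider $\bar A$. Suppose
  that it acts geometrically on $X$, and apply Lemma~\ref{lem:model}. We
  first find two sides of the triangle with vertices $\xi_Q$, $\xi_{P_+}$
  and $\xi_{P_-}$.

  By Lemma~\ref{lem:tree}, $\partial\ms(L_\pm)$ is a union of hemispheres
  bounded by the circle through $\xi_{t_\pm}$ and $\xi_{s_\pm}$, and any two
  of them form a round sphere. The elements $z_Q$ and $z_{P_\pm}$ centralize
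  $L_\pm$. They have no common nontrivial power modulo $L_\pm$ by
  Remark~\ref{rem:wind}, since some reflection lies in neither $Q$ nor
  $P_\pm$. So $\xi_Q$ and $\xi_{P_\pm}$ lie in different hemispheres. In the
  model, the vectors for $Q$ and $P_\pm$ have the same sum
  $(\kappa,\pm\mu,0)$ as those for $t_\pm$ and $s_\pm$, so they lie on
  opposite sides of the plane spanned by the latter two. The four points
  are therefore isometric to their models. In particular, the geodesic from
  $\xi_Q$ to $\xi_{P_\pm}$ has its model length, and it crosses the edge from
  $\xi_{t_\pm}$ to $\xi_{s_\pm}$ at the point $m_\pm$ corresponding to
  $(\kappa,\pm\mu,0)$.

  The path through $\xi_{L_0}$ shows that the third side is no longer than
  its model. The three model vertices are linearly independent, so the
  perimeter is less than $2\pi$. By the $\cat(1)$ inequality,
  $\angle(m_+,m_-)$ is at most the angle between the vectors
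  $(\kappa,\pm\mu,0)$.

  Now let $Y$ be the cross section of $Z(Q)$, on which $\bar Q$ acts
  geometrically. The boundary of $\ms(Z(Q))$ is the suspension of
  $\partial Y$, with one pole at $\xi_Q$, and we use bars for projections
  to $\partial Y$. In the model, this corresponds to projecting onto the
  plane orthogonal to $(\kappa,0,-1)$. With
  $\epsilon=\kappa/\sqrt{1+\kappa^2}$, the projected vectors have
  orthonormal coordinates
  \[ \bar t_\pm\colon(2\epsilon,0),\qquad
     \bar m_\pm\colon(\epsilon,\pm\mu),\qquad
     \bar s_\pm\colon(-\epsilon,\pm\mu),\qquad
     \bar M\colon(-\epsilon,0). \]
  So $\bar m_\pm$ is an interior point of the edge $E_\pm$ from
  $\bar t_\pm$ to $\bar s_\pm$, at distance
  $\omega=\arctan(\mu/\epsilon)<\pi/2$ from $\bar t_\pm$. The points
  $m_\pm$ are at their model distance from the pole, so the spherical law
  of cosines and the previous paragraph give
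  \begin{equation}\label{eq:short}
    \angle(\bar m_-,\bar m_+)\le2\omega<\pi .
  \end{equation}

  Consider the geodesic from $\bar m_-$ to $\bar m_+$. The edges $E_-$ and
  $E_+$ are disjoint by Lemma~\ref{lem:disjoint}, and their interiors are
  open by Proposition~\ref{prop:open}. Thus the geodesic leaves $E_-$
  through an endpoint and later enters $E_+$ through an endpoint.

  The path from $\bar m_-$ through $\bar s_-$ and $\bar M$ to $\bar s_+$ has
  length $\pi$, as the coordinates show. It is part of the path of the
  sequence $(t_-,s_-,z_M,s_+)$, with suitable terms inverted, and this
  sequence is reduced by Remark~\ref{rem:wind}. By Lemma~\ref{lem:local},
  $\angle(\bar m_-,\bar s_+)=\pi$. In the same way,
  $\angle(\bar m_+,\bar s_-)=\pi$. So our geodesic contains neither
  $\bar s_+$ nor $\bar s_-$. It must leave $E_-$ through $\bar t_-$ and
  enter $E_+$ through $\bar t_+$. These two points are distinct, so its
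  length is greater than $2\omega$. This contradicts \eqref{eq:short}.
\end{proof}

\section{Larger Artin groups}

It remains to pass from a group to its spherical parabolic subgroups. We
need two results about an arbitrary Artin group $A$ with a standard
parabolic subgroup $P$. First, the preimage in $A$ of the Coxeter group of
$P$ retracts onto $P$, because the corresponding Salvetti complexes admit
an equivariant retraction \cite[Theorem~2.2]{GP12}. Second, the
intersection of two parabolic subgroups is parabolic. This is proved in
\cite{CGGW19} when $A$ is spherical and in the preprint \cite{OA2} in
general. Our only use of \cite{OA2} is in the next proof, when $A$ is not
spherical.

\begin{prop}[Heredity]\label{prop:hered}
  If $A$ is a $\cat(0)$ Artin group and $P$ is an irreducible spherical
  parabolic subgroup, then $\bar P$ is a $\cat(0)$ group.
\end{prop}

\begin{proof}
  Assume that $P$ is standard, and let $g$ centralize $Z(P)$. Then
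  $P\cap gPg^{-1}$ is a parabolic subgroup of $P$ containing $z_P$, so it
  equals $P$ by Remark~\ref{rem:wind}. The same holds for $g^{-1}$, and
  thus $g$ normalizes $P$.

  The image of $g$ in $W$ normalizes the Coxeter group of $P$. The shortest
  element of its coset permutes the simple reflections of that group, so
  its positive lift $h$ permutes the generators of $P$. The element
  $gh^{-1}$ normalizes $P$ and lies in a subgroup that retracts onto $P$,
  so it acts on $P$ by an inner automorphism. Hence $P\cdot C(P)$ has
  finite index in $C(Z(P))$.

  By Proposition~\ref{prop:cent}, $\bar P\times K$ is a $\cat(0)$ group,
  where $K=C(P)/Z(P)$. The group $K$ is finitely generated, so its
  centralizer $\bar P\times Z(K)$ is also $\cat(0)$. In particular $Z(K)$
  is finitely generated, and $\bar P\times\Z^k$ is $\cat(0)$ for some $k$.
  One more application of Proposition~\ref{prop:cent} removes the last
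  factor.
\end{proof}

\begin{thm}[Artin groups that are not $\cat(0)$]\label{thm:main}
  An Artin group with a parabolic subgroup of type $D_4$, $F_4$ or $H_4$
  is not a $\cat(0)$ group.
\end{thm}

\begin{proof}
  Combine Theorem~\ref{thm:four} and Proposition~\ref{prop:hered}.
\end{proof}

\begin{cor}[Spherical and euclidean types]
  The Artin groups of the following types are not $\cat(0)$:
  \begin{gather*}
    D_n\ (n\ge4),\quad E_6,\quad E_7,\quad E_8,\quad F_4,\quad H_4,\\
    \widetilde B_n\ (n\ge4),\quad\widetilde D_n\ (n\ge4),\quad
    \widetilde E_6,\quad\widetilde E_7,\quad\widetilde E_8,\quad
    \widetilde F_4 .
  \end{gather*}
\end{cor}

\begin{rem}[Remaining cases]
  The Artin groups of types $A_n$, $B_n$, $\widetilde A_n$ and
  $\widetilde C_n$ are subgroups of finite index in braid groups or in
  their central quotients \cite{CC05}. They are therefore all $\cat(0)$ if
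  the braid groups are, a question that we do not decide. We also do not
  treat the types $\widetilde B_3$ and $\widetilde G_2$. Finally, the
  conjugacies used in Sections~\ref{sec:three} and~\ref{sec:four} are lost
  in subgroups of finite index, so the argument does not show that the
  groups in Theorem~\ref{thm:main} fail to be virtually $\cat(0)$.
\end{rem}

\begin{thebibliography}{CGGW19}

\bibitem[Be03]{Be03} D. Bessis, \emph{The dual braid monoid}, Ann. Sci.
  \'Ecole Norm. Sup. \textbf{36} (2003).

\bibitem[BP23]{BP23} M. Blufstein and L. Paris, \emph{Parabolic subgroups
  inside parabolic subgroups of Artin groups}, Proc. Amer. Math. Soc.
  \textbf{151} (2023).

\bibitem[BC02]{BC02} N. Brady and J. Crisp, \emph{Two-dimensional Artin
  groups with CAT(0) dimension three}, Geom. Dedicata \textbf{94} (2002).

\bibitem[BM15]{BM15} N. Brady and J. McCammond, \emph{Factoring euclidean
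  isometries}, Internat. J. Algebra Comput. \textbf{25} (2015).

\bibitem[Br00]{Br00} T. Brady, \emph{Artin groups of finite type with three
  generators}, Michigan Math. J. \textbf{47} (2000).

\bibitem[BM10]{BM10} T. Brady and J. McCammond, \emph{Braids, posets and
  orthoschemes}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[BW02]{BW02} T. Brady and C. Watt, \emph{A partial order on the
  orthogonal group}, Comm. Algebra \textbf{30} (2002).

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of
  non-positive curvature}, Springer, 1999.

\bibitem[BS72]{BS72} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und
  Coxeter-Gruppen}, Invent. Math. \textbf{17} (1972).

\bibitem[Ch]{Ch} R. Charney, \emph{Problems related to Artin groups},
  problem list, American Institute of Mathematics.

\bibitem[CC05]{CC05} R. Charney and J. Crisp, \emph{Automorphism groups of
  some affine and finite type Artin groups}, Math. Res. Lett. \textbf{12}
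  (2005).

\bibitem[Cr99]{Cr99} J. Crisp, \emph{Injective maps between Artin groups},
  Geometric group theory down under, de Gruyter, 1999.

\bibitem[CP05]{CP05} J. Crisp and L. Paoluzzi, \emph{On the classification
  of CAT(0) structures for the 4-string braid group}, Michigan Math. J.
  \textbf{53} (2005).

\bibitem[CGGW19]{CGGW19} M. Cumplido, V. Gebhardt, J. Gonz\'alez-Meneses
  and B. Wiest, \emph{On parabolic subgroups of Artin--Tits groups of
  spherical type}, Adv. Math. \textbf{352} (2019).

\bibitem[De72]{De72} P. Deligne, \emph{Les immeubles des groupes de tresses
  g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972).

\bibitem[De82]{De82} V. Deodhar, \emph{On the root system of a Coxeter
  group}, Comm. Algebra \textbf{10} (1982).

\bibitem[Go02]{Go02} E. Godelle, \emph{Morphismes injectifs entre groupes
  d'Artin--Tits}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem[GP12]{GP12} E. Godelle and L. Paris, \emph{$K(\pi,1)$ and word
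  problems for infinite type Artin--Tits groups, and applications to
  virtual braid groups}, Math. Z. \textbf{272} (2012).

\bibitem[HKS16]{HKS16} T. Haettel, D. Kielak and P. Schwer, \emph{The
  6-strand braid group is CAT(0)}, Geom. Dedicata \textbf{182} (2016).

\bibitem[Je23]{Je23} S. Jeong, \emph{The seven-strand braid group is
  CAT(0)}, Manuscripta Math. \textbf{171} (2023).

\bibitem[KL96]{KL96} M. Kapovich and B. Leeb, \emph{Actions of discrete
  groups on nonpositively curved spaces}, Math. Ann. \textbf{306} (1996).

\bibitem[LP01]{LP01} C. Labru\`ere and L. Paris, \emph{Presentations for
  the punctured mapping class groups in terms of Artin groups}, Algebr.
  Geom. Topol. \textbf{1} (2001).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex
  of curves II: hierarchical structure}, Geom. Funct. Anal. \textbf{10}
  (2000).

\bibitem[MS17]{MS17} J. McCammond and R. Sulway, \emph{Artin groups of
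  Euclidean type}, Invent. Math. \textbf{210} (2017).

\bibitem[OA1]{OA1} OpenAI, \emph{An Artin group with no geometric CAT(0)
  action}, preprint, 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Parabolic intersections in Artin groups},
  preprint, 2026, github.com/openai/math.

\bibitem[Pa97]{Pa97} L. Paris, \emph{Parabolic subgroups of Artin groups},
  J. Algebra \textbf{196} (1997).

\bibitem[PV96]{PV96} B. Perron and J.-P. Vannier, \emph{Groupe de
  monodromie g\'eom\'etrique des singularit\'es simples}, Math. Ann.
  \textbf{306} (1996).

\bibitem[St59]{St59} R. Steinberg, \emph{Finite reflection groups}, Trans.
  Amer. Math. Soc. \textbf{91} (1959).

\end{thebibliography}

\end{document}
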